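\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TV}{\mathrm d_{\mathrm{TV}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Bern}{\mathsf{Bern}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\wed}{\mathrm{wed}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Sph}{\mathbb G(\mathbf q,p,d)}
\newcommand{\Gau}{\mathbb W(\mathbf q,p,d)}
\newcommand{\Nul}{\mathbb M(n,p)}

\begin{document}
\title{Cycles Determine the Detection Threshold of Random Geometric Graphs Under Arbitrary Masks}
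\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the dimension at which a random geometric graph becomes indistinguishable from an Erd\H os--R\'enyi graph when only the pairs in an arbitrary mask are observed. For latent vectors on the sphere, edge density $p\le\frac12$, and a mask with $\cyc_k$ cycles of length $k$, the threshold is
\[
d^*=\max_{k\ge3}\big((p\log\tfrac1p)^k\,\cyc_k\big)^{1/(k-2)}.
\]
The total variation distance tends to zero if $d\gg d^*$ and to one if $d\ll d^*$. There is no logarithmic gap and no assumption on the mask. We only require $d$ to exceed a fixed power of $\log(n/p)$. For constant $p$, the same formula with weighted counts holds for hidden masks in which every pair has its own noise level. For Gaussian latent vectors and $p$ bounded away from $\frac12$, the threshold is set by triangles, $4$-cycles and wedges.

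The hardness proof combines a mutual information recursion, a vertex order that reduces this recursion to a sum over cycles, and a replacement of the latent vectors in $\log\frac1p$ blocks of coordinates.
\end{abstract}

\section{Introduction}

A random geometric graph (RGG) assigns a random vector in $\mathbb R^d$ to each of $n$ vertices and joins two vertices when their inner product is large. As $d$ grows, the graph approaches an Erd\H os--R\'enyi graph of the same density $p$. A central problem is to find the dimension at which the geometry can no longer be detected.

When every pair is observed and $p$ is constant, the answer is $d\asymp n^3$, as shown by Bubeck, Ding, Eldan and R\'acz \cite{BDER}. For sparse graphs the conjectured answer is $(np\log\frac1p)^3$ \cite{BDER,LMSY}. After progress in \cite{BBN,LMSY,HMS,DMS1}, Du, Mao, Sun, Wu and Xu \cite{DMS2} proved this for $p\ge n^{-1+\delta}$.

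Less is known when only the pairs in a \emph{mask} carry latent information. Brennan, Bresler and Huang \cite{BBH} studied Wishart matrices under general known masks and showed that the structure of the mask matters. Their sufficient conditions for indistinguishability transfer to graphs, but they do not improve as $p\to0$ and need not be tight for graphs even at constant $p$. Liu and R\'acz \cite{LR} gave bounds for a hidden random mask, with a polynomial gap. Bangachev and Bresler \cite{BB} treated partial observations for low-degree tests. G\"obel, Pappik and Schiller \cite{GPS} found the thresholds, up to a factor $\log n$, for known and hidden random masks in the complete bipartite graph at constant $p$.

In this paper we determine the threshold for \emph{every} known mask at every density, and for every profile of independent noise levels at constant density.

\subsection{The model and associated testing problems}
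Throughout, $n\ge3$ and $0<p\le\frac12$. We put $L=\log\frac1p$ and $h=pL$. A \emph{profile} $\mathbf q=(q_e)$ assigns a number in $[0,1]$ to each pair $e\subseteq[n]$.

\begin{definition}[The distributions $\Sph$, $\Gau$ and $\Nul$]
Draw $x_1,\dots,x_n$ independently and uniformly from $\mathbb S^{d-1}$. Let $Y_{ij}=\mathbf 1(\sqrt d\ip{x_i}{x_j}\ge\tau)$, with $\tau$ chosen so that $\E Y_{ij}=p$. Independently for each pair $e$, set $M_e=Y_e$ with probability $q_e$, and otherwise draw a fresh $M_e\sim\Bern(p)$. The law of $M$ is $\Sph$.

The law $\Gau$ is defined in the same way from $x_i\sim\mathcal N(0,\mathbf I_d)$ and $Y_{ij}=\mathbf 1(\ip{x_i}{x_j}/\sqrt d\ge\tau)$. Under $\Nul$, the entries are i.i.d.\ $\Bern(p)$.
\end{definition}

\begin{problem}
Given $\mathbf q$ and $M$, distinguish $H_0:M\sim\Nul$ from $H_1:M\sim\Sph$, or from $H_1:M\sim\Gau$.
\end{problem}

A known mask is a profile with values in $\{0,1\}$. Intermediate values describe a hidden random mask.

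\subsection{Results}
We identify a subgraph $\alpha$ with its edge set. Put $w_e=q_e^2$, and write $w_\alpha=\prod_{e\in\alpha}w_e$, and likewise for other edge weights. Let $\cyc_k$ be the sum of $w_\alpha$ over all cycles of length $k$, and let $\wed$ be the sum over all wedges (paths with two edges). Define
\[
d_k=(h^k\cyc_k)^{1/(k-2)},\qquad d^*=\max_{k\ge3}d_k,\qquad \kappa=\min_{e:\,q_e>0}\max\{p,q_e\},
\]
with $\kappa=1$ if $\mathbf q=0$. Thus $\kappa=1$ for every known mask, and $\kappa\ge p$ always. Asymptotic statements refer to $n\to\infty$, with all other parameters allowed to depend on $n$.

\begin{theorem}[Thresholds for spherical latent vectors]\label{thm:sph}
There are absolute constants $C_0,C$ such that the following holds for every profile.
\begin{enumerate}
\item[(i)] If $d\ge C_0\log^3(n/p)$, then
\[
\TV(\Sph,\Nul)\le C\sqrt{d^*/(\kappa^3d)}+e^{-d^{1/3}}.
\]
\item[(ii)] If $d\ge\log^{50}(n/p)$ and $d\ll d^*$, then $\TV(\Sph,\Nul)=1-o(1)$.
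\end{enumerate}
\end{theorem}

So $d^*$ is the threshold whenever $\kappa$ is bounded below. For Gaussian vectors, fluctuations of the norms give one more signal, whose scale is $d_\wedge=h\tau^2\sqrt{\wed}$. At $p=\frac12$ we have $\tau=0$ and the two models coincide.

\begin{theorem}[Thresholds for Gaussian latent vectors]\label{thm:gau}
The following holds for every profile.
\begin{enumerate}
\item[(i)] If $d\ge C_0\log^3(n/p)$, then
\[
\TV(\Gau,\Nul)\le C\sqrt{d^*/(\kappa^3d)}+Cd_\wedge/d+e^{-d^{1/3}}.
\]
\item[(ii)] Fix $\varepsilon>0$, let $p\le\frac12-\varepsilon$ and $d\ge\log^{50}(n/p)$, and put $d^\circ=\max\{d_3,d_4,d_\wedge\}$. Then $d^*\le C_\varepsilon\max\{1,d^\circ\}$. If $d\ll d^\circ$, then $\TV(\Gau,\Nul)=1-o(1)$.
\end{enumerate}
\end{theorem}

\textbf{Optimal tests.} The tests in Theorem \ref{thm:sph} are signed counts of cycles, or of paths between two fixed vertices, of length $O(\log n)$. Those in Theorem \ref{thm:gau} have degree at most six and run in polynomial time. So if $\kappa$ is bounded below, no mask creates a computational--statistical gap in the setting of Theorem \ref{thm:gau}(ii).

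\textbf{All cycle lengths matter on the sphere.} A mask consisting of $N$ disjoint $k$-cycles has $d^*=(h^kN)^{1/(k-2)}$. No finite list of subgraph counts can therefore replace $d^*$. High degrees alone do not help the tester, in contrast to the wedge and edge conditions of \cite{BBH}.

\textbf{Homogeneous profiles.} Let $q_e=q$ on $K_{n,m}$ with $m\ge n$, and fix $p$. Then $d^*=O(1+nmq^4)$ and $d_\wedge=O(\tau^2m\sqrt n\,q^2)$. For a known random mask of density $q$, Markov's inequality gives the same bounds in probability with $q^2$ replaced by $q$. For $d\gg\log^3m$, this removes the factor $\log n$ from the hardness results of \cite{GPS}. (On a bipartite graph, the direction of the threshold is immaterial.)

For $q_e=q$ on $K_n$ and fixed $p$, the threshold is $n^3q^6$, matching the test of \cite{LR}. For the complete mask and $p\ge1/n$ we have $d^*\asymp(nh)^3$, and $d\gg d^*$ implies the hypothesis of Theorem \ref{thm:sph}(i). This gives the threshold of \cite{DMS2} in total variation, without the restriction $p\ge n^{-1+\delta}$.

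\section{Technical Contributions}

\subsection{Bounding relative entropy by lollipops}
As in \cite{BG,BBN,BBH,LMSY}, we add one vertex at a time and use the chain rule. We must then control the posterior law of the earlier latent vectors. The cavity recursion of \cite{DMS2} does this for harmonic polynomials of bounded degree. We instead recurse on mutual information, in the spirit of information percolation \cite{PW20}.

A \emph{lollipop} $\Lambda$ is a cycle together with a path, possibly of length zero, that starts at a marked vertex and meets the cycle only in its last vertex. The marked vertex is the \emph{tip}. Given an order of the vertices, $\Lambda$ is \emph{admissible} if the tip is its largest vertex. Let $H$ denote binary entropy.

\begin{proposition}[Lollipop bound]\label{prop:lol}
Let $u_1,\dots,u_n$ be independent and uniform on $\mathbb S^{D-1}$, where $D$ exceeds an absolute constant. Let $Y_{ij}=\mathbf 1(\ip{u_i}{u_j}\ge s_{ij})$ for arbitrary real $s_{ij}$, and put $\pi_e=\E Y_e$. For every order of the vertices,
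\[
\KL\Big(Y\,\Big\|\,\bigotimes_e\Bern(\pi_e)\Big)\le2\sum_{\Lambda\text{ admissible}}\Big(\frac CD\Big)^{|\Lambda|-2}\prod_{e\in\Lambda}H(\pi_e)^{1/4}.
\]
\end{proposition}

The factor $1/D$ per step comes from an entropy inequality for random caps. It is related to the inequality of Carlen, Lieb and Loss \cite{CLL} and to the cap concentration of \cite{LMSY}.

\subsection{From lollipops to cycles}
If the mask has very high degrees, lollipops can outweigh cycles by far. We show that when cycles have small total weight, some order makes the admissible lollipops negligible as well. This is a weighted relative of the weak colouring numbers of Kierstead and Yang \cite{KY}.

\subsection{Reducing sparse graphs to dense ones}
Proposition \ref{prop:lol} has the wrong power of $p$. To repair this, we split the coordinates into about $L$ blocks and replace one block at a time by independent noise, as in Lindeberg's method. Given the other blocks, only a fraction of order $p$ of the pairs is close enough to the threshold for the current block to matter. Each step is thus essentially a dense problem in dimension $d/L$, on a random submask of density of order $p$. This produces the factor $h/d$ per edge.

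\subsection{Testing without regularity}
Signed cycle counts need not concentrate on an irregular mask. We show that either one of them does, or some pair of vertices is joined by so many paths that a signed path count succeeds. Such path statistics are familiar from community detection \cite{HS}. To bound overlaps, we use that Taylor terms missing a centered edge cancel. This idea comes from \cite{GPS}, where it is applied to characteristic functions.

\section{Outlook}
We do not determine the threshold when $p$ and the nonzero $q_e$ tend to zero together, since the two parts of Theorem \ref{thm:sph} then differ by a power of $\kappa$. We have not optimized the exponent $50$, and we make no claim for $d<C_0\log^3(n/p)$. The recursion of Section \ref{sec:rec} uses the sphere only through the independence of the edges of a star and through Lemma \ref{lem:cap}, so it may apply to other homogeneous latent spaces.

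\section{Preliminaries}
The letters $C,c$ denote positive absolute constants. From now on $d\ge C_0\log^3(n/p)$ with $C_0$ large. In particular $L^3\le d/C_0$ and $n,1/p\le e^{d^{1/3}}$. We write $\kl(x\|y)$ for the divergence of two Bernoulli laws, and $\|\cdot\|_{S_r}$ for Schatten norms.

\textbf{Inner products.} Let $\rho$ be the inner product of two independent uniform points of $\mathbb S^{D-1}$. The variable $\sqrt D\rho$ is $1$-subgaussian. Its density $\phi_D(s)\propto(1-s^2/D)_+^{(D-3)/2}$ is log-concave. Expanding the logarithm gives, for all $s$,
\begin{equation}\label{eq:dens}
1-C(1+s^4)/D\le\phi_D(s)/\phi(s)\le1+C/D,
\end{equation}
where $\phi$ is the standard Gaussian density. Let $\bar F$ and $\bar\Phi$ be the upper tails of $\phi_d$ and $\phi$. For $-1\le s=O(\sqrt L)$, it follows that
\begin{equation}\label{eq:tail}
\bar F(s)=\bar\Phi(s)\big(1+O(L^2/d)\big),\qquad \phi_d(s)/\bar F(s)\asymp1+|s|.
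\end{equation}
If $\bar F(s)\in[p/2,3p/2]$, then $s$ lies in this range and $1+|s|\asymp\sqrt L$.

\textbf{Entropy and concentration.} We use the variational inequality
\begin{equation}\label{eq:dv}
s(\E_\mu X-\E_\nu X)\le\KL(\mu\|\nu)+\log\E_\nu e^{s(X-\E_\nu X)}.
\end{equation}
If $X$ is subgaussian under $\nu$ with variance proxy $v$, it gives $(\E_\mu X-\E_\nu X)^2\le2v\KL(\mu\|\nu)$. A $1$-Lipschitz function has variance proxy $O(1/d)$ on $\mathbb S^{d-1}$, and $O(1)$ under a $1$-strongly log-concave law \cite{Led}.

\textbf{Spherical harmonics.} The dimension $N_j$ of the space of harmonics of degree $j\ge1$ on $\mathbb S^{D-1}$ increases with $j$, and $N_j\ge(D/j)^j$. If $Z$ is such a harmonic with $\|Z\|_2=1$, then
\begin{equation}\label{eq:hyp}
\|Z\|_\infty\le\sqrt{N_j},\qquad \|Z\|_r\le r^{j/2}\quad(r\ge2).
\end{equation}
The second bound is Gaussian hypercontractivity \cite[Theorem 9.21]{OD} applied to the homogeneous extension of $Z$.

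Let $P_j$ be the Gegenbauer polynomial with $P_j(1)=1$, so that $\sqrt{N_j}P_j(\ip{\cdot}{y})$ is a normalized harmonic. A kernel $\psi(\ip xy)$ defines an operator $T_\psi$. It acts on degree $j$ by $\theta_j=\E[\psi(\rho)P_j(\rho)]$, and $\sum_jN_j\theta_j^2=\E\psi^2$.

\begin{lemma}[Spectrum of a sparse kernel]\label{lem:spec}
Let $D=d$, $0\le\psi\le1$ and $\E\psi=O(p)$. Then, for $j\ge1$,
\[
\sqrt{N_j}|\theta_j|\le Cp\big(C(1+L/j)\big)^{j/2},\qquad \sum_{j\ge2}N_j|\theta_j|^3\le\frac{Cp^3L^3}d,\qquad \|T_\psi\|_{S_3}\le Cp.
\]
\end{lemma}
\begin{proof}
H\"older's inequality and \eqref{eq:hyp} give $\sqrt{N_j}|\theta_j|\le(\E\psi)^{1-1/r}r^{j/2}$. Taking $r=2+L/j$ proves the first claim. For $j\le j_0=\lfloor\sqrt d\rfloor$, it yields
\[
N_j|\theta_j|^3\le Cp^3\big(C(j+L^3)/d\big)^{j/2}.
\]
The sum of these bounds over $2\le j\le j_0$ is $O(p^3L^3/d)$. Since $|\theta_j|\le N_j^{-1/2}$ and $\sum N_j\theta_j^2\le1$, the terms with $j>j_0$ sum to at most $N_{j_0}^{-1/2}\le p^3/d$. Adding $j=0,1$ gives the last claim.
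\end{proof}

The next lemma is a special case of the comparison with erasure channels in \cite{PW17}.

\begin{lemma}[Noise acts like erasure]\label{lem:era}
Let $\mu,\nu$ be laws of binary vectors, with $\nu$ a product. Independently for each $e$, replace coordinate $z_e$ by a sample of $\Bern(a_e+(b_e-a_e)z_e)$, where $0\le a_e\le b_e\le1$. Call the resulting laws $\mu',\nu'$. Let $\mathcal R$ contain each $e$ independently with probability $\eta_e=(b_e-a_e)^2/(b_e(1-a_e))$, read as $0$ if $a_e=b_e$. Then
\[
\KL(\mu'\|\nu')\le\E_{\mathcal R}\KL(\mu_{\mathcal R}\|\nu_{\mathcal R}).
\]
\end{lemma}
\begin{proof}
Put $z'=a+(b-a)z$. Then $z'\ge bz$ and $1-z'\ge(1-a)(1-z)$. Changing variables in $\kl(x\|y)=\int_y^x\frac{x-z}{z(1-z)}\,dz$ gives $\kl(x'\|y')\le\eta\,\kl(x\|y)$. By the chain rule, processing coordinate $e$ alone leaves divergence at most
\[
\eta_e\KL(\mu\|\nu)+(1-\eta_e)\KL(\mu_{-e}\|\nu_{-e}).
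\]
Now induct over the coordinates.
\end{proof}

For the noise in our model, $a_e=(1-q_e)p$ and $b_e=a_e+q_e$. Hence $\eta_e\le\min\{1,2w_e/\kappa\}$.

\section{Information-Theoretic Hardness}
We allow the thresholds to vary slightly, which will also cover the Gaussian model.

\begin{proposition}\label{prop:main}
In the spherical model, give each pair its own threshold $s_e$, with $p_e=\bar F(s_e)\in[p/2,3p/2]$. Let $P$ be the resulting law of $M$, and let $Q$ be the product of its marginals. Then
\[
\TV(P,Q)\le C\sqrt{d^*/(\kappa^3d)}+e^{-2d^{1/3}}.
\]
\end{proposition}

Theorem \ref{thm:sph}(i) is the case $p_e=p$. In the proof we may assume $d^*\le c\kappa^3d$.

\subsection{Choosing the order}
\begin{lemma}[Ordering lemma]\label{lem:order}
Let $t_e\in[0,\frac18]$ be edge weights with $\sum_{\alpha\text{ cycle}}32^{|\alpha|}t_\alpha<1$. Then there is an order of the vertices with
\[
\sum_{\Lambda\text{ admissible}}t_\Lambda\le\sum_{\alpha\text{ cycle}}2|\alpha|\,t_\alpha.
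\]
\end{lemma}

The proof is in Section \ref{sec:def}. We apply the lemma to $t_e=C_1\eta_eh/d$, with $C_1$ a large constant. Since $h^k\cyc_k\le(d^*)^{k-2}$,
\begin{equation}\label{eq:cycsum}
\sum_{\alpha\text{ cycle}}32^{|\alpha|}t_\alpha\le\frac1{d^2}\sum_{k\ge3}\Big(\frac C\kappa\Big)^k\Big(\frac{d^*}d\Big)^{k-2}\le\frac{Cd^*}{\kappa^3d^3}<1.
\end{equation}
Fix the resulting order. Then $\sum_\Lambda t_\Lambda\le Cd^*/(\kappa^3d^3)$, where the sum is over admissible lollipops.

\subsection{Replacing one block at a time}
Split the coordinates into $b=\lceil L\rceil$ blocks of sizes $D_l\in[d/(2b),2d/b]$. Write block $l$ of $x_i$ as $r_i^lu_i^l$, with $r_i^l\ge0$ and $u_i^l$ a unit vector. The $u_i^l$ are independent, uniform, and independent of the radii.

Call $r_i=(r_i^l)_l$ \emph{good} if
\[
\sum_l\big(r_i^l-\sqrt{D_l/d}\big)^2\le\epsilon_0:=(Ld)^{-1/2}.
\]
The square root of the left side is $1$-Lipschitz in $x_i$. Also $\Var((r_i^l)^2)\le2D_l/d^2$, so the left side has mean at most $2b/d\le\epsilon_0/4$. Hence
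\begin{equation}\label{eq:bad}
\PP(r_i\text{ is not good})\le2e^{-c\sqrt{d/L}}\le e^{-10d^{1/3}}.
\end{equation}
Good radii satisfy $r_i^l\le2\sqrt{D_l/d}$. Let $\mathcal G$ be the event that all $r_i$ are good.

Let $\zeta_e^l$ be independent variables with the law of $\ip{u_1^l}{u_2^l}$. For $0\le m\le b$ and $e=ij$, put
\[
V_e^m=\sqrt d\Big(\sum_{l\le m}r_i^lr_j^l\zeta_e^l+\sum_{l>m}r_i^lr_j^l\ip{u_i^l}{u_j^l}\Big).
\]
Let $P_m$ be the law of $M$ when $Y_e=\mathbf 1(V_e^m\ge s_e)$, so that $P_0=P$. Jointly over all pairs,
\begin{equation}\label{eq:rot}
(V^m_{ij})_{i<j}\overset{\mathrm{law}}=(\sqrt d\ip{x_i}{g_{ij}x_j})_{i<j},
\end{equation}
where the $g_{ij}$ are independent Haar elements of $O(D_1)\times\dots\times O(D_m)$.

\begin{lemma}[One replacement step]\label{lem:step}
For $1\le m\le b$,
\[
\TV(P_{m-1},P_m)\le\PP(\mathcal G^c)+D_m\Big(\sum_{\Lambda\text{ admissible}}t_\Lambda\Big)^{1/2}.
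\]
\end{lemma}
\begin{proof}
Let $\mathcal F$ be generated by the radii, the $\zeta^l$ with $l<m$, and the $u^l$ with $l>m$. Put $\pi_e=\PP(V_e^m\ge s_e\mid\mathcal F)$. Given $\mathcal F$, the vector $Y$ at stage $m-1$ is as in Proposition \ref{prop:lol}, with $D=D_m$. At stage $m$ it has law $\bigotimes\Bern(\pi_e)$.

Apply Lemma \ref{lem:era}, and then Proposition \ref{prop:lol} with empty caps for the pairs outside $\mathcal R$. The conditional divergence between the two laws of $M$ is at most
\begin{equation}\label{eq:cond}
2\sum_{\Lambda\text{ admissible}}(C/D_m)^{|\Lambda|-2}\,\eta_\Lambda\prod_{e\in\Lambda}H(\pi_e)^{1/4}.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\E\Big[\mathbf 1_{\mathcal G}\prod_{e\in\Lambda}H(\pi_e)^{1/4}\Big]\le(Cp)^{|\Lambda|}.
\end{equation}

Write $V_e^m=V_e'+\sqrt d\,r_i^mr_j^m\zeta_e^m$, where $V'_e$ is $\mathcal F$-measurable. On $\mathcal G$, the second term is conditionally subgaussian with variance proxy at most $16D_m/d\le32/L$. Define $s$ by $\bar F(s)=3p/2$, so that $s_e\ge s$. Since $H(\pi)^{1/4}\le C\pi^{1/5}$, on $\mathcal G$ we get
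\[
H(\pi_e)^{1/4}\le C\psi(V_e'),\qquad \psi(v)=\exp\big(-cL(s-v)_+^2\big).
\]
The function $\psi$ is nondecreasing and the $\zeta_e^m$ are independent and symmetric. Hence
\[
\prod_{e\in\Lambda}\psi(V'_e)\le2^{|\Lambda|}\,\E\Big[\prod_{e\in\Lambda}\psi(V_e^m)\Bigm|\mathcal F\Big].
\]
Log-concavity of $\bar F$ and \eqref{eq:tail} give $\bar F(s-y)\le\frac32pe^{C\sqrt Ly}$ for $y\ge0$. Therefore
\[
\E\psi(\sqrt d\rho)=\int_0^\infty\bar F(s-y)\,2cLy\,e^{-cLy^2}\,dy\le Cp.
\]

Now use \eqref{eq:rot} and fix the $g_e$. Integrate out the path of $\Lambda$ from its tip. Each of its edges contributes $\E\psi\le Cp$. The remaining $k$-cycle contributes the trace of a product of $k$ operators, each equal to $T_\psi$ times a unitary. By H\"older's inequality and Lemma \ref{lem:spec}, this trace is at most $\|T_\psi\|_{S_3}^k\le(Cp)^k$. This proves \eqref{eq:claim}.

As $p/D_m\le Ch/d$, the expectation of \eqref{eq:cond} on $\mathcal G$ is at most $D_m^2\sum_\Lambda t_\Lambda$. Convexity of total variation and Pinsker's inequality finish the proof.
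\end{proof}

Since $\sum_mD_m=d$, we obtain
\begin{equation}\label{eq:hyb}
\TV(P,P_b)\le b\,\PP(\mathcal G^c)+C\sqrt{d^*/(\kappa^3d)}.
\end{equation}

\subsection{Removing the radii}
At stage $b$, the $Y_e$ are independent given the radii. Denote their conditional means by $\Pi_e(r_i,r_j)$. By \eqref{eq:rot}, averaging $\Pi_e$ over either argument gives exactly $p_e$.

\begin{lemma}\label{lem:radii}
If $r,r'$ are good, then $|\Pi_e(r,r')-p_e|\le\gamma_0:=Cp\sqrt{L/d}$.
\end{lemma}
\begin{proof}
We have $\Pi_e=\PP(\sum_lv_lX_l\ge s_e)$, where the $X_l$ are independent with densities $\phi_{D_l}$ and $v_l^2=d(r^lr'^l)^2/D_l\le32/b$.

Write $(r^l)^2=(1+\epsilon_l)D_l/d$, and define $\epsilon'_l$ likewise. Then $\sum_lD_l\epsilon_l=0$ and $\sum_l\epsilon_l^2D_l/d\le9\epsilon_0$. Thus
\[
\|v\|^2=1+\sum_l\epsilon_l\epsilon_l'D_l/d=1+O(\epsilon_0).
\]
By \eqref{eq:dens}, the density of $(X_l)$ relative to a standard Gaussian vector $G$ lies between $1-C\sum_l(1+G_l^4)/D_l$ and $1+Cb^2/d$. Moreover,
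\[
\E[G_l^4\mid\ip vG\ge s_e]\le C(1+v_l^4L^2)\le C.
\]
Hence $\Pi_e=\bar\Phi(s_e/\|v\|)(1+O(L^2/d))$. By \eqref{eq:tail}, this is $p_e(1+O(L\epsilon_0+L^2/d))$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Condition $P_b$ on $\mathcal G$. The $r_i$ remain independent. Given the radii, draw independent bits $B_e$ with means $\frac12+(\Pi_e-p_e)/(2\gamma_0)$.

Put $\bar p_e=q_ep_e+(1-q_e)p$. We can generate $M$ from $B$ by the channels of Lemma \ref{lem:era} with parameters $\bar p_e\mp q_e\gamma_0$. These channels send uniform bits to $Q$. Their coefficients are at most $Cw_e\gamma_0^2/p\le Cw_eh/d$.

Fix a set $\mathcal R$ of pairs. Reveal $B$ on a spanning forest of $\mathcal R$, in an order in which each edge reaches a new vertex. By \eqref{eq:bad}, each bit has conditional mean within $\delta=e^{-10d^{1/3}}/\gamma_0$ of $\frac12$. Each remaining edge of $\mathcal R$ adds at most $\log2$ to the divergence from uniform, and there are no more such edges than cycles in $\mathcal R$. Lemma \ref{lem:era} and the computation in \eqref{eq:cycsum} give
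\[
\KL\big(P_b(\cdot\mid\mathcal G)\,\|\,Q\big)\le4n\delta^2+\sum_{k\ge3}(Ch/d)^k\cyc_k\le4n\delta^2+Cd^*/d^3.
\]
Combine this with Pinsker's inequality, \eqref{eq:bad} and \eqref{eq:hyb}.
\end{proof}

\subsection{Gaussian latent vectors}\label{sec:gau}
\begin{proof}[Proof of Theorem \ref{thm:gau}(i)]
Put $R_i=\|x_i\|$. Given the norms, the model is spherical with densities $\Pi_{ij}=\bar F(\tau d/(R_iR_j))$.

Call $R_i$ good if $|R_i-\sqrt d|\le10d^{1/6}$. This fails with probability at most $e^{-10d^{1/3}}$. From $\E\Pi_{ij}=p$ and the subgaussian tail we get $0\le\tau\le C\sqrt L$. On good norms, \eqref{eq:tail} bounds the partial derivatives of $\log\Pi_{ij}$ by $C(1+\tau)\tau/\sqrt d$. Thus $\log\Pi_{ij}$ varies there by at most $CLd^{-1/3}$, and so $\Pi_{ij}\in[p/2,3p/2]$. It also follows that $\Pi_{ij}$ is $C\sqrt{p\vartheta}$-Lipschitz on good norms, where
\[
\vartheta=h\tau^2/d.
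\]

By Proposition \ref{prop:main}, it remains to treat the following model. The $R_i$ are independent and conditioned to be good. Given them, the $M_e$ are independent with means $p+q_e(\Pi_e-p)$. Its marginals are within $2e^{-10d^{1/3}}$ of $p$, so we may compare it with their product.

The conditioned law of $R_i$ is $1$-strongly log-concave, so $\Pi_e$ has variance proxy $Cp\vartheta$. Order the pairs arbitrarily. For $e=ij$, bounding $\kl$ by $\chi^2$ and applying \eqref{eq:dv} gives
\[
I(M_e;M_{<e})\le\frac{Cw_e}p\Var\big(\E[\Pi_e\mid M_{<e}]\big)\le C\vartheta w_e\,I(R_i,R_j;M_{<e}).
\]
Revealing the other norms can only increase the last term, because they are independent of $(R_i,R_j)$. By conditional independence, that term is then at most the sum of $I(R;M_f)\le C\vartheta w_f$ over the pairs $f\ne e$ that meet $e$. The divergence from the product is therefore
\[
\sum_eI(M_e;M_{<e})\le C\vartheta^2\wed=C(d_\wedge/d)^2.\qedhere
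\]
\end{proof}

\section{Proof of Proposition \ref{prop:lol}}

\subsection{An entropy inequality for random caps}
Let $\sigma$ be the uniform measure on $\mathbb S^{D-1}$. Let $K_y$ be the cap of measure $\pi$ centered at $y$.

\begin{lemma}\label{lem:cap}
For every probability measure $\mu$ on $\mathbb S^{D-1}$,
\[
F:=\E_{y\sim\sigma}\,\kl(\mu(K_y)\|\pi)\le\frac{C\sqrt{H(\pi)}}D\,\KL(\mu\|\sigma).
\]
\end{lemma}
\begin{proof}
By taking complements, assume $0<\pi\le\frac12$. Let $\mathcal K=\KL(\mu\|\sigma)<\infty$ and $g=d\mu/d\sigma$. We give three bounds on $F$.

First, $F=H(\pi)-\E H(\mu(K_y))\le H(\pi)$. This suffices if $\mathcal K\ge D\sqrt{H(\pi)}$.

Second, let $\varphi(x)=x\log x-x+1$ and $z=\pi(x-1)/(1-\pi)$. For $0\le x\le1/\pi$,
\[
\kl(x\pi\|\pi)=\pi\varphi(x)+(1-\pi)\varphi(1-z)\le C\pi\varphi(x),
\]
because $\varphi(1-z)\le z^2\le2\pi\min\{|x-1|,(x-1)^2\}$. Jensen's inequality gives
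\[
F\le C\,\E_y\int_{K_y}\varphi(g)\,d\sigma=C\pi\mathcal K.
\]
This suffices if $\sqrt{H(\pi)}\le1/D$.

Third, let $\lambda_j$ be the eigenvalues of the kernel $(\mathbf 1_{K_y}(x)-\pi)/\sqrt{\pi(1-\pi)}$. Let $g_j$ be the component of $g$ of degree $j$. Bounding $\kl$ by $\chi^2$,
\[
F\le\sum_{j\ge1}\lambda_j^2\|g_j\|_2^2,\qquad \sum_{j\ge1}N_j\lambda_j^2=1.
\]
Apply \eqref{eq:dv} to linear functions, for $\mu$ and for the uniform law on a cap. This gives $\|g_1\|_2^2\le2\mathcal K$ and $\lambda_1^2\le4H(\pi)/D$.

Now let $Z$ be a harmonic of degree $j\ge2$ with $\|Z\|_2=N_j^{-1/2}$, so that $|Z|\le1$. Let $r\ge2$ be an integer. If $r\le j$, then $\E|Z|^r\le1/N_j\le1/N_r\le(r/D)^r$. If $r>j$, put $r'=2r/j\in(2,r]$. Then \eqref{eq:hyp} gives
\[
\E|Z|^r\le\E|Z|^{r'}\le(r'^{\,j}/N_j)^{r'/2}\le(2r/D)^r.
\]
Since $\E Z=0$, we get $\log\E e^{sDZ}\le Cs^2$ for $|s|\le c$. By \eqref{eq:dv}, $\E_\mu Z\le C(\sqrt{\mathcal K}+\mathcal K)/D$. Hence $\|g_j\|_2^2\le CN_j(\mathcal K+\mathcal K^2)/D^2$, and
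\[
F\le\frac{8H(\pi)\mathcal K}D+\frac{C(\mathcal K+\mathcal K^2)}{D^2}.
\]
This suffices in the remaining case, where $\mathcal K<D\sqrt{H(\pi)}$ and $1/D<\sqrt{H(\pi)}$.
\end{proof}

\subsection{The recursion}\label{sec:rec}
Put $H_e=H(\pi_e)$ and $\beta_e=C\sqrt{H_e}/D$. Write $Y_{[A]}$ for the entries inside a vertex set $A$, and $Y_{v,A}$ for those between $v$ and $A$. For disjoint sets $U,S$ and $v\notin U\cup S$, define
\[
J(v,U,S)=I(Y_{v,U};\,u_v,Z),\qquad Z=(u_S,Y_{[U\cup S]}).
\]
We think of $S$ as the set of vertices whose latent vectors have been revealed.

\begin{lemma}\label{lem:rec}
List $U$ in nonincreasing order of $H_{vj}$. For $j\in U$, let $U_{<j}$ and $U_{>j}$ be the parts of the list before and after $j$. Then
\[
J(v,U,S)\le\sum_{j\in U}\beta_{vj}\Big(\sum_{s\in S\cup U_{<j}}H_{js}+J(j,U_{>j},S\cup U_{<j})\Big).
\]
\end{lemma}
\begin{proof}
The entries $Y_{v,U_{<j}}$ are functions of $u_v$ and $u_{U_{<j}}$. So the chain rule gives
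\[
J(v,U,S)\le\sum_{j\in U}I(Y_{vj};\,u_v,Z,u_{U_{<j}}).
\]
The vector $u_v$ is uniform and independent of $(Z,u_U)$. Apply Lemma \ref{lem:cap} to the conditional law of $u_j$ given $(Z,u_{U_{<j}})$. It bounds the $j$-th term by $\beta_{vj}I(u_j;Z,u_{U_{<j}})$.

Put $S'=S\cup U_{<j}$, $U'=U_{>j}$ and $Z'=(u_{S'},Y_{[U'\cup S']})$. The data $(Z,u_{U_{<j}})$ consist of $Z'$, $Y_{j,U'}$ and $Y_{j,S'}$. Also $u_j$ is independent of $Z'$. Hence
\[
I(u_j;Z,u_{U_{<j}})\le I(u_j;Y_{j,U'}\mid Z')+\sum_{s\in S'}H_{js}\le J(j,U',S')+\sum_{s\in S'}H_{js}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lol}]
Let $U_v$ be the set of vertices smaller than $v$. The entries of $Y_{v,U_v}$ are independent, by rotation invariance. The divergence therefore equals
\[
\sum_vI(Y_{v,U_v};Y_{[U_v]})\le\sum_vJ(v,U_v,\emptyset).
\]
Iterate Lemma \ref{lem:rec} until $U$ is empty. This gives a sum of terms
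\[
\beta_{v_0v_1}\cdots\beta_{v_{m-1}v_m}H_{v_ms},\qquad m\ge1,
\]
where $v_0,\dots,v_m,s$ are distinct and $v_0$ is the largest. The vertex $s$ was revealed at some step $i<m$, because it preceded $v_{i+1}$ in the list of $v_i$. Thus $H_{v_is}\ge H_{v_iv_{i+1}}$, and
\[
\sqrt{H_{v_iv_{i+1}}}\le(H_{v_iv_{i+1}}H_{v_is})^{1/4}.
\]
The path $v_0\cdots v_ms$ and the edge $sv_i$ form an admissible lollipop $\Lambda$ with $m+2$ edges. Since all $H_e\le1$, the term is at most $(C/D)^{|\Lambda|-2}\prod_{e\in\Lambda}H_e^{1/4}$. Each lollipop arises at most twice, once for each orientation of its cycle.
\end{proof}

\section{Deferred Proofs}\label{sec:def}

\begin{proof}[Proof of Lemma \ref{lem:order}]
We build the order from the bottom. Let $U$ be the set of vertices placed so far. A \emph{link} is a path with at least one edge, both ends outside $U$, and interior in $U$. We place next any vertex whose links have total weight at most $\frac12$.

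Regard unplaced vertices as larger than placed ones. By construction, for each placed $a$, the paths from $a$ to a larger vertex with interior smaller than $a$ have total weight at most $\frac12$. Splitting a path at its successive maxima gives two consequences.
\begin{enumerate}
\item[(a)] For $u\in U$, the paths from $u$ that stay in $U$ until their last vertex, which is outside $U$, have total weight at most $\sum_{j\ge1}2^{-j}=1$.
\item[(b)] If all vertices get placed, then for each $u$ the paths from $u$ that end at their largest vertex have total weight at most $\sum_{j\ge0}2^{-j}=2$.
\end{enumerate}
Applying (b) at each vertex of each cycle proves the lemma. It remains to show that the procedure cannot get stuck.

Suppose that $U\ne[n]$ and every $a\notin U$ has links of total weight more than $\frac12$. By (a), the links from $a$ with a given first edge have weight at most $\frac18$. So we can split the edges at $a$ into two classes, each of which starts links of total weight at least $\frac18$.

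For every $a$ and each class, independently pick a link with probability proportional to its weight. A pick equals a given link $\alpha$ with probability at most $8t_\alpha$. The union of the picks has minimum degree at least two, so it contains a cycle.

Choose a cycle in the union, and a partition of it into arcs each contained in a pick, with as few arcs as possible. We claim that the arcs come from distinct picks. Suppose that two come from the same pick $\alpha$. The cycle is not contained in $\alpha$, so one of the two stretches between these arcs has an edge outside $\alpha$. That stretch contains a subpath through this edge which meets $\alpha$ exactly in its two ends. Closing the subpath along $\alpha$ gives a cycle with fewer arcs, a contradiction.

For a fixed arc $A$, sum over all picks the probability of containing $A$. There are two orientations, and by (a) the extensions at either end have total weight at most $1$. So this sum is at most $16t_A$. A cycle $\alpha$ has at most $2^{|\alpha|}$ partitions into arcs. Independence of distinct picks and a union bound now give
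\[
1\le\sum_{\alpha\text{ cycle}}32^{|\alpha|}t_\alpha,
\]
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof that $d^*\le C_\varepsilon\max\{1,d^\circ\}$ in Theorem \ref{thm:gau}(ii)]
Sort the pairs by decreasing weight. Those that come first at both endpoints form a matching. Let $A_1$ be its weighted adjacency matrix, and let $A_0$ be that of the other pairs. Put $X=\cyc_4+\wed$.

Each pair $e$ outside the matching has a neighbour $f$ with $w_f\ge w_e$, so $w_e^4\le w_ew_f$. Counting closed walks gives $\|A_0\|_{S_4}^4\le CX$ and $\|A_1A_0\|_{S_2}^2\le X$.

A cycle has no two consecutive matching edges. So $\cyc_k$ is at most a sum of at most $2^k$ traces of words of total length $k$ in the blocks $A_0$ and $A_1A_0$. For $k\ge4$, H\"older's inequality gives $\cyc_k\le(CX)^{k/4}$. Hence $d_k\le C\max\{1,h^2\sqrt X\}$.

Finally, $\ip{x_1}{x_2}/\sqrt d$ has bounded density, so $\tau\ge c\varepsilon$. By Section \ref{sec:gau} we have $1+\tau\asymp\sqrt L$. Thus $\tau^2\asymp_\varepsilon L$, and $h^2\sqrt X\le d_4+C_\varepsilon d_\wedge$.
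\end{proof}

\section{Algorithmic upper bounds}
In this section $d\ge\log^{50}(n/p)$ and $n\to\infty$. Put $\xi_e=(M_e-p)/\sqrt{p(1-p)}$. The products $\xi_\alpha$ are orthonormal under $\Nul$. Unless stated otherwise, expectations are taken under the spherical alternative.

\subsection{Expected signed weights}
Let $K(\rho)=\mathbf 1(\sqrt d\rho\ge\tau)$ and $f_1=(K-p)/\sqrt{p(1-p)}$. Let $T=T_{f_1}$, with eigenvalues $\lambda_j$. Let $f_m$ be the kernel of $T^m$, and put
\[
\lambda=\lambda_1,\qquad a_m=\sqrt d\,\lambda^m.
\]
For a path $\alpha$ of length $m$ from $u$ to $v$, we have $\E[\xi_\alpha\mid x_u,x_v]=q_\alpha f_m(\ip{x_u}{x_v})$. Each $f_m$ has mean zero.

\begin{lemma}\label{lem:ker}
We have $\lambda^2\asymp h/d$ and $\|f_m\|_\infty\le a_md/p$. Uniformly in $k\ge3$ and $m\ge2$, with $r=L+8$,
\[
\tr T^k=(1+o(1))d\lambda^k,\qquad \|f_m-a_m\sqrt d\rho\|_r=o(a_m).
\]
\end{lemma}
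\begin{proof}
The first claim follows from $\E[\sqrt d\rho K]=\frac{d-\tau^2}{d-1}\phi_d(\tau)$ and \eqref{eq:tail}. Lemma \ref{lem:spec} gives $\sum_{j\ge2}N_j|\lambda_j|^3=o(d\lambda^3)$. This implies $|\lambda_j|\le\lambda$ and the trace formula.

For $m\ge2$ we have $f_m=\sum_j\lambda_j^mN_jP_j$. Hence $\|f_m\|_\infty\le\lambda^{m-2}\le a_md/p$, and the case $m=1$ is immediate. The term $j=1$ equals $a_m\sqrt d\rho$. By \eqref{eq:hyp} and Lemma \ref{lem:spec}, for $2\le j\le j_0=\lfloor\sqrt d\rfloor$,
\[
\lambda_j^2\|N_jP_j\|_r\le Cp\big(Cr(j+L^2)/d\big)^{j/2}.
\]
These terms sum to $O(prL^2/d)=o(a_2)$. For $j>j_0$ use $\|N_jP_j\|_r\le N_j^{1-1/r}$. Those terms sum to at most $N_{j_0}^{-1/r}=o(a_2)$. Multiplying by $\lambda^{m-2}$ finishes the proof.
\end{proof}

By H\"older's inequality, for $m\ge2$ we obtain
\begin{equation}\label{eq:m1}
\|f_m\|_4\le Ca_m,\qquad \E[|f_m|^3\mid K=1]^{1/3}\le C\sqrt L\,a_m.
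\end{equation}
For single edges,
\begin{equation}\label{eq:m2}
|f_1|\le Ca_1L^{-1/2}(1+K/p),\qquad \E[\xi_e^2\mid x]\le C(1+K/p).
\end{equation}

\begin{lemma}[Cancellation for small patterns]\label{lem:small}
Let $\rho_e$ be the inner products of $j\le d^{1/40}$ independent uniform points of $\mathbb S^{d-1}$. Let the functions $\psi_e$ satisfy $\E|\psi_e(\rho_e)|\le b_e$ and $\|\psi_e\|_\infty\le e^{d^{1/40}}b_e$. If $r$ of them have mean zero, then for large $d$,
\[
\Big|\E\prod_e\psi_e(\rho_e)\Big|\le Cd^{-r/12}\prod_eb_e.
\]
\end{lemma}
\begin{proof}
View $\rho$ as a symmetric matrix with zero diagonal. Its density is proportional to $\det(\mathbf I+\rho)^{(d-j-1)/2}$ on the set where $\mathbf I+\rho$ is positive definite \cite[Theorem 5.1.3]{Mui}. Relative to the product $\nu$ of its marginals, the density is therefore $c_0e^\Psi$, where
\[
\Psi(\rho)=\tfrac{d-j-1}2\log\det(\mathbf I+\rho)-\tfrac{d-3}2\sum_e\log(1-\rho_e^2).
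\]
For complex entries of modulus at most $\delta=d^{-1/3}/j$, the function $\Psi$ is analytic. Its quadratic terms nearly cancel, so $|\Psi|\le C(dj^3\delta^3+j^3\delta^2)\le C$ there.

Let $\mathcal B$ be the real box $\{\max_e|\rho_e|\le d^{-0.45}\}$. Under either law, its complement has probability at most $j^2e^{-d^{0.1}/2}$. In particular $c_0=O(1)$.

Let $\mathcal P$ be the Taylor polynomial of $c_0e^\Psi$ of total degree less than $r$. By Cauchy's estimate, the homogeneous part of degree $i$ is at most $C(\max_e|\rho_e|/\delta)^i$. Hence $|c_0e^\Psi-\mathcal P|\le Cd^{-r/12}$ on $\mathcal B$, and $|\mathcal P|\le Cd^r$ whenever all $|\rho_e|\le1$.

Every monomial of $\mathcal P$ omits a variable whose function has mean zero. So $\E_\nu[\mathcal P\prod_e\psi_e]=0$. The Taylor remainder on $\mathcal B$ contributes at most $Cd^{-r/12}\prod b_e$. The complement of $\mathcal B$ contributes at most
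\[
Cj^2e^{-d^{0.1}/2}\,d^re^{j^2d^{1/40}}\prod_eb_e,
\]
which is smaller because $r\le j^2\le d^{1/20}$.
\end{proof}

Put $\ell_0=\lceil\log n\rceil$. Let $\alpha,\alpha'$ have the same length, at most $4\ell_0$. Suppose that they are paths with the same ends, or cycles with at least three common vertices. Their common vertices cut each of them into $j$ \emph{pieces}. A piece is \emph{shared} if it is a common edge. A piece of $\alpha'$ is \emph{lone} if no piece of $\alpha$ has the same ends. If there are $r$ lone pieces, then
\begin{equation}\label{eq:pair}
q_\alpha q_{\alpha'}|\E\xi_\alpha\xi_{\alpha'}|\le C^jd^{-r/12}\,w_\alpha\prod_{\substack{\chi\text{ unshared}\\ \text{piece of }\alpha'}}a_{|\chi|}^2w_\chi.
\end{equation}
To see this, integrate out all vertices that are not common. Each pair of common vertices then carries one of four kernels: the constant $1$, a kernel $f_m$, a product $f_mf_{m'}$ with $\max\{m,m'\}\ge2$, or the kernel $\E[\xi_e^2\mid x]$ of a shared edge. By \eqref{eq:m1} and \eqref{eq:m2}, the last three have $L^1$ norms $O(a_m)$, $O(a_ma_{m'})$ and $O(1)$. Apply Lemma \ref{lem:small}. The unshared pieces of $\alpha$ and of $\alpha'$ agree in number and in total length, so they give the same product of the $a_m$. This proves \eqref{eq:pair}.

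For cycles with exactly two common vertices, all four pieces have the same ends. Then \eqref{eq:m1} and \eqref{eq:m2} give \eqref{eq:pair} directly with $r=0$, up to an extra factor $L$ when some piece is a single edge.

We will sum \eqref{eq:pair} over the order in which $\alpha'$ visits a given set of common vertices. Each step has at most two choices that are not lone, and at most $j\le d^{1/12}$ lone choices. So the factors $d^{-r/12}$ sum to at most $3^j$.

\subsection{Signed paths}
Let $B=B(n)\to\infty$. Define
\[
g_\ell=a_\ell^2\max_{u\ne v}\sum_{\substack{\alpha\text{ path from }u\text{ to }v\\|\alpha|=\ell}}w_\alpha,\qquad \gamma(\ell)=B^{\ell-1}\ell^{-4}.
\]

\begin{lemma}\label{lem:path}
If $g_\ell\ge\gamma(\ell)$ for some $2\le\ell\le4\ell_0$, then a signed path count distinguishes the hypotheses with error $o(1)$.
\end{lemma}
\begin{proof}
Take the least such $\ell$, and a pair $u,v$ attaining $g_\ell$. Summing over the paths of length $\ell$ from $u$ to $v$, put $X=\sum q_\alpha\xi_\alpha$ and $W=\sum w_\alpha$. Under the null, $\E X^2=W$. Under the alternative,
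\[
\E[X\mid x_u,x_v]=Wf_\ell=\sqrt{Wg_\ell}\,\big(\sqrt d\ip{x_u}{x_v}+o_{\PP}(1)\big).
\]

Paths with disjoint interiors are conditionally independent. So $\E\Var(X\mid x_u,x_v)$ is at most the sum of the left side of \eqref{eq:pair} over pairs with $j\ge2$. Let $(m_i)$ and $(\ell_i)$ be the lengths of the pieces of $\alpha$ and $\alpha'$. By symmetry, at the cost of a factor $2$, we may assume $\prod m_i\le\prod\ell_i$. We may then insert the factor $\prod(\ell_i/m_i)^2\ge1$.

Given $\alpha$, the $m_i$ determine the common vertices. Given also the order of visits and the $\ell_i$, the sum over the $i$-th piece of $\alpha'$ is at most $C\gamma(\ell_i)$. For $\ell_i\ge2$ this holds by minimality of $\ell$, and for $\ell_i=1$ because $a_1^2\le C$. By induction on $j$,
\[
\sum_{m_1+\dots+m_j=\ell}\ \prod_im_i^{-2}\le14^{j-1}\ell^{-2}.
\]
Using this once for $(m_i)$ and once for $(\ell_i)$, we get
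\[
\E\Var(X\mid x_u,x_v)\le2W\sum_{j\ge2}C^jB^{\ell-j}\big(14^{j-1}\ell^{-2}\big)^2=O(Wg_\ell/B).
\]
Thus $X/\sqrt{Wg_\ell}$ converges in law to a standard Gaussian. Since $g_\ell\ge B/16\to\infty$, the test $|X|\ge\sqrt Wg_\ell^{1/4}$ succeeds.
\end{proof}

\subsection{Signed cycles}
Put $z_k=d^2\lambda^{2k}\cyc_k$. By Lemma \ref{lem:ker},
\[
c^k(d_k/d)^{k-2}\le z_k\le C^k(d_k/d)^{k-2}.
\]

\begin{lemma}\label{lem:cycle}
Let $3\le k\le2\ell_0$ and $z_k\ge B^{3k}$. Then a signed path or cycle count of length at most $2k-2$ distinguishes the hypotheses with error $o(1)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:path}, we may assume $g_m\le B^m$ for $2\le m\le2k-2$. For $3\le\ell\le2k-2$, let $X_\ell=\sum q_\alpha\xi_\alpha$, summed over all $\ell$-cycles. Under the null it has mean zero and variance $\cyc_\ell$. Under the alternative, $(\E X_\ell)^2=(1+o(1))\cyc_\ell z_\ell$.

By rotation invariance, cycles with at most one common vertex are uncorrelated. For pairs with at least three common vertices, we sum \eqref{eq:pair}. There are at most $2^\ell$ choices each for the common vertices and for the lengths of the pieces of $\alpha'$. So these pairs contribute at most $\cyc_\ell(CB)^\ell$ to the variance.

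The same bound holds for pairs with two common vertices and no shared edge. Indeed, if one piece is a single edge, we may assume by symmetry that it belongs to $\alpha'$. The extra factor $L$ is then absorbed, because $La_1^2\le C$.

The remaining pairs meet in exactly one edge and its ends. They contribute at most $CLa_{\ell-1}^2\sum w_{\alpha\cup\alpha'}$, which we bound in two ways. Fixing $\alpha$ gives $CL\ell B^\ell\cyc_\ell$. Alternatively, deleting the shared edge leaves a cycle of length $2\ell-2$, and each such cycle arises at most $2\ell$ times. This gives
\[
CL\ell a_{\ell-1}^2\cyc_{2\ell-2}=CL\ell a_1^2\,\cyc_\ell\,z_{2\ell-2}/z_\ell.
\]
Altogether,
\[
\frac{\Var X_\ell}{(\E X_\ell)^2}\le\frac{(CB)^\ell}{z_\ell}+CL\ell\min\Big\{\frac{B^\ell}{z_\ell},\ \frac{a_1^2z_{2\ell-2}}{z_\ell^2}\Big\}.
\]
If $z_{2k-2}\ge LB^{4k}$, take $\ell=2k-2$ and use the first term of the minimum. Otherwise take $\ell=k$ and use the second, noting that $L^2a_1^2\le CpL^3\le C$. In both cases the ratio tends to zero and $z_\ell\to\infty$. Chebyshev's inequality finishes the proof.
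\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sph}(ii)]
Let $\omega=d^*/d\to\infty$ and $B=\omega^{1/10}$. Let $k$ attain $d^*$. Then $z_k\ge(c\omega^{1/3})^k\ge B^{3k}$. If $k\le2\ell_0$, apply Lemma \ref{lem:cycle}.

Otherwise, cut each $k$-cycle into at least two paths with fixed lengths $\ell_i\in[\ell_0,2\ell_0]$. Summing over the cut vertices gives
\[
z_k\le\prod_i(ng_{\ell_i})\le e^k\prod_ig_{\ell_i}.
\]
Hence $g_{\ell_i}\ge\gamma(\ell_i)$ for some $i$, and Lemma \ref{lem:path} applies.
\end{proof}

\subsection{Gaussian latent vectors}
\begin{proof}[Proof of the remaining claim of Theorem \ref{thm:gau}(ii)]
Constants may now depend on $\varepsilon$. We keep the notation of Section \ref{sec:gau}, and let $\lambda$ be the eigenvalue for a cap of measure $p$. Then $\vartheta\asymp L\lambda^2$. Call $R_i$ \emph{typical} if $|R_i-\sqrt d|\le d^{1/50}$. This fails with probability at most $e^{-cd^{1/25}}=o((p/nd)^{10})$. By passing to subsequences, it suffices to treat the following three cases.

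\emph{Case 1: $d\ll d_k$ for $k=3$ or $k=4$.} Condition on typical norms. The model is spherical, and each pair has its own cap, of measure $\Pi_e=p(1+O(Ld^{-0.48}))$. The kernel of the pair $e$ has eigenvalues
\[
\lambda_{0,e}=\frac{\Pi_e-p}{\sqrt{p(1-p)}}=O(\lambda d^{0.03}),\qquad \lambda_{1,e}=(1+o(1))\lambda,
\]
and its higher eigenvalues obey Lemma \ref{lem:spec}. Eigenvalues multiply along a path. So Lemma \ref{lem:ker} holds for all paths and cycles of length at most six. The only change is that a path kernel of length $m$ has mean $O(d^{-1/4}a_m)$ instead of zero. Splitting each lone kernel into its mean and its centered part recovers \eqref{eq:pair}. The proofs of Lemmas \ref{lem:path} and \ref{lem:cycle} then apply, uniformly over typical norms, with $B=(d_k/d)^{1/10}$.

\emph{Case 2: $\vartheta\Delta\to\infty$, where $\Delta=\max_v\sum_{e\ni v}w_e$.} Put
\[
\mu(R)=\frac{\bar\Phi(\tau\sqrt d/R)-p}{\sqrt{p(1-p)}}.
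\]
On typical norms, $\mu'\asymp\sqrt\vartheta$. Since $R_v$ has bounded density, for each fixed $\delta>0$,
\begin{equation}\label{eq:ball}
\PP\big(|\mu(R_v)|\le\delta\sqrt\vartheta\big)\le C\delta+o(1).
\end{equation}
Let $v$ attain $\Delta$, and put $X=\sum_{e\ni v}q_e\xi_e$. Given a typical $x_v$, the summands are independent, so $X$ has mean $\Delta\mu(R_v)$ and variance $O(\Delta)$. Thus $|X|/\sqrt\Delta\to\infty$ in probability. Under the null, $\E X^2=\Delta$.

\emph{Case 3: $d\ll d_\wedge$, $\vartheta\Delta=O(1)$ and $d_4=O(d)$.} By averaging over random partitions, there are vertex classes $V_0,V_1,V_2$ such that the wedges with center in $V_0$ and one leaf in each of $V_1,V_2$ have total weight $W\ge\wed/27$. Note that $W\gg\vartheta^{-2}$. Let $X=\sum q_\alpha\xi_\alpha$, summed over these wedges. Its null variance is $W$. By \eqref{eq:ball},
\[
\E X=W\,\E\mu(R_v)^2\ge c\vartheta W.
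\]

Vertex-disjoint wedges are independent. Otherwise $\alpha\cup\alpha'$ is a tree or a $4$-cycle. In a tree, the edges are independent given the norms. Also $\|\lambda_{0,e}\|_4=O(\sqrt\vartheta)$, by the Lipschitz bound of Section \ref{sec:gau}. So a tree with $i=|\alpha'\setminus\alpha|$ contributes $O(\vartheta^iw_{\alpha\cup\alpha'})$ to the variance. Summing over $\alpha'$ and $i\le2$ gives $O(W(1+\vartheta\Delta)^2)=O(W)$.

By the estimates of Case 1, the $4$-cycles contribute
\[
O(d\lambda^4\cyc_4)=O\big(L^2/(d\vartheta^2)\big)=O(W).
\]
Hence $\Var X=O(W)=o((\E X)^2)$, and Chebyshev's inequality applies.
\end{proof}

\end{document}
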